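\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{enumerate}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{cont}[subsection]{Contents}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\str}{str}
\begin{document}
\title[On the Chow groups of abelian varieties]{On the Chow groups of abelian varieties over the algebraic closure of a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}
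\begin{abstract} We show that every abelian variety over $\overline{\mathbb F}_p$ is a direct factor of a product of Jacobians, up to an isogeny whose degree divides a power of $p(p-1)$. Consequently the integral Tate conjecture for one-cycles holds unconditionally for all these abelian varieties, at every prime not dividing $p(p-1)$. The curves which we use are reductions of Drinfeld modular curves, attached to the function fields of suitable curves on Hilbert modular varieties.
\end{abstract}
\footnotetext[1]{\it 2020 Mathematics Subject Classification. \rm 14C25, 14K15, 11G09, 14G15.}
\maketitle

\section{Introduction}

Let $p$ be a prime number, let $k$ be an algebraic closure of $\mathbb F_p$, and let $A$ be an abelian variety of dimension $g\geq1$ over $k$. By a product of Jacobians we mean the variety $\Pic^0(C)$, where $C$ is a smooth projective curve which need not be connected. Our main result is the following

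\begin{thm}\label{summand} There are a product of Jacobians $J$ over $k$ and homomorphisms $\alpha:A\rightarrow J$ and $\beta:J\rightarrow A$ such that $\beta\circ\alpha$ is multiplication by a positive integer all of whose prime factors divide $p(p-1)$.
\end{thm}

For a prime $l\neq p$, we say that a class in $H^{2i}(A,\mathbb Z_l(i))$ is a Tate class if it is fixed by some power of the Frobenius of a model of $A$ over a finite field. From Theorem \ref{summand} we deduce the integral Tate conjecture for one-cycles:

\begin{thm}\label{tate} Let $l$ be a prime which does not divide $p(p-1)$. Then the image of the cycle class map
$$CH_1(A)\otimes\mathbb Z_l\longrightarrow H^{2g-2}(A,\mathbb Z_l(g-1))$$
is the group of all Tate classes.
\end{thm}

\begin{cor}\label{divided} Let $l$ be as above and let $\theta\in H^2(A,\mathbb Z_l(1))$ be the class of a divisor. Then $\theta^i/i!$ lies in the image of $CH^i(A)\otimes\mathbb Z_l$ for every $i$.
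\end{cor}

In particular the minimal class $\theta^{g-1}/(g-1)!$ of a principal polarisation is algebraic with $\mathbb Z_l$-coefficients. The same holds for the Chern character of the Poincar\'e bundle, that is, for the Fourier transform. Note that the excluded primes depend neither on $A$ nor on its dimension. When $p=2$ every prime $l\neq p$ is covered.

The integral Tate conjecture is false in general (see \cite{CTSz}). Over finite fields it fails in codimension two even for geometrically rational varieties, by the work of Pirutka \cite{Pi} and P\'al \cite{Pa}. For one-cycles over $k$ it is expected to hold, because Schoen \cite{Sc} derived it from the Tate conjecture for divisors on all surfaces over finite fields. His argument needs that conjecture for hyperplane sections of large degree, so it gives nothing unconditional for abelian varieties. Without hypotheses, the conclusion of Theorem \ref{tate} was known, for all $l\neq p$, for abelian threefolds by Totaro \cite{To}, and for products of Jacobians by Beckmann and de Gaay Fortman \cite{BG}. The connection between this problem and direct summands of Jacobians is explained in \cite{BG}, \cite{Vo} and \cite{SS1}. Recent results on one-cycles over finite fields, for the cube of the Fermat cubic and for rationally connected varieties, are in \cite{SS2} and \cite{TX}.

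The theorems above are of interest when $l$ is small compared to $g$, and in this range their analogues over $\mathbb C$ are false. Engel, de Gaay Fortman and Schreieder \cite{EGS} proved that the minimal class of a very general principally polarised complex abelian variety is not algebraic when $g\geq4$. Engel and Schreieder \cite{ES} showed that its smallest algebraic multiple is divisible by every prime $l\leq g/2$. So the curves in Theorem \ref{summand} cannot come from a construction which works over every field.

We get them from the Langlands correspondence. We realise the Tate module of $A$ as a direct summand of a stalk of a rank two local system $\rho$ on a curve $B$ over a finite field. By Drinfeld's theorem $\rho$ occurs in the Tate module of a modular curve over the function field of $B$. It is a direct summand if there are no unwanted congruences between automorphic forms. These congruences are governed by an adjoint $L$-value, and we remove them by moving $B$ on a surface. The relation between congruences and adjoint $L$-values goes back to Hida \cite{Hi} and Wiles \cite{Wi} (for function fields see \cite{Pap}). Choosing a member of a linear system through its monodromy and the Chebotarev theorem is the method of \cite{Sc}. Transvections produced by colliding singularities are familiar from the work of Katz \cite{Ka2} and Hall \cite{Ha}.

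We prove nothing at the primes dividing $p(p-1)$, and these always include $2$ (see Remark \ref{excluded}). Nor do we control the finite field over which our cycles are defined.

\begin{cont} In Section 2 we embed an arbitrary graded lattice as a direct summand in a complete intersection ring. In Section 3 we give a criterion for a local system over such a ring to be a direct summand of the Tate module of a Drinfeld modular curve. Section 4 contains a lemma on symplectic groups. It is used in Section 5 to find curves satisfying the criterion on any surface which carries a sufficiently rigid local system. In Section 6 we construct such a surface from Hilbert modular varieties. The results stated above are proved in Section 7.
\end{cont}

\section{Lattices and complete intersections}

From now on $l$ is a prime which does not divide $p(p-1)$. In particular $l$ is odd. We write $\Fitt$ for the zeroth Fitting ideal, and $\Omega_R$ for the module of continuous differentials of a complete local $\mathbb Z_l$-algebra $R$.

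\begin{defn} A {\it coefficient ring} is a reduced local complete intersection $T$, finite and flat over $\mathbb Z_l$, whose residue field $\mathbb F$ has more than nine elements. We let $\mathfrak m$ denote its maximal ideal, we let $\Lambda\subseteq T$ be the ring of Witt vectors of $\mathbb F$, and we put $\mathfrak d_T=\Fitt(\Omega_T)$.
\end{defn}

\begin{prop}\label{lattice} Let $\mathcal O$ be the ring of integers of a finite extension $E$ of $\mathbb Q_l$ whose residue field has more than nine elements. Let $M$ be a free $\mathcal O$-module of rank $r\geq2$, and let $M\otimes E=L_1\oplus\cdots\oplus L_r$ be a decomposition into lines. Then there are a finite set $\Sigma$, disjoint subsets $\Sigma_1,\ldots,\Sigma_r$ of $\Sigma$, a coefficient ring $T$ which is an $\mathcal O$-subalgebra of finite index in $\mathcal O^\Sigma$, and $\mathcal O$-linear maps $\iota:M\rightarrow T$ and $\pi:T\rightarrow M$, such that the following holds:
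\begin{enumerate}
\item[$(a)$] the composition $\pi\circ\iota$ is the identity,
\item[$(b)$] we have $\iota(L_j)\subseteq E^{\Sigma_j}$ and $\pi(E^{\Sigma_j})\subseteq L_j$ for every $j$, and $\pi$ kills the functions which vanish on every $\Sigma_j$.
\end{enumerate}
\end{prop}
\begin{proof} Choose an endomorphism $\Theta$ of $M$ which acts on the lines $L_j$ by distinct scalars $c_j$ in the maximal ideal of $\mathcal O$, and put $P(t)=\prod_j(t-c_j)$. Choose non-zero vectors $v_j\in L_j\cap M$, and non-zero forms $w_j\in M^\vee$ which vanish on $L_i$ for $i\neq j$. After multiplying all of them by $l^n$, for a large $n$, we have
$$l^{2n}M\subseteq\sum_j\mathcal Ov_j\subseteq l^nM,\qquad l^{2n}M^\vee\subseteq\sum_j\mathcal Ow_j\subseteq l^nM^\vee.$$
Fix coordinates $x_1,\ldots,x_r$ on $M$ and $y_1,\ldots,y_r$ on $M^\vee$. Let $g_i$ be the monic separable polynomial whose roots are the $i$-th coordinates of $0,v_1,\ldots,v_r$. Let $X\subset l^nM$ be the finite set where all the $g_i(x_i)$ vanish, and put $G(x)=\prod_ig_i'(x_i)$. Define $h_i$, $Y\subset l^nM^\vee$ and $H(y)$ in the same way from $0,w_1,\ldots,w_r$. Put
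$$f(t,x,y)=P(t)+\langle(t-\Theta)x,y\rangle,\qquad T=\mathcal O[t,x,y]/(g_i(x_i),h_i(y_i),f).$$
This ring is obtained from $\mathcal O$ by successively adjoining roots of monic polynomials, so it is a finite flat complete intersection. As $n$ is large, for every $(x,y)\in X\times Y$ the polynomial $f(t,x,y)$ has $r$ distinct roots in the maximal ideal of $\mathcal O$, by Hensel's lemma. Hence $T$ is a local subring of finite index in $\mathcal O^\Sigma$, where $\Sigma$ is the set of solutions $(t,x,y)$. Let $\Sigma_j$ be the subset where $t=c_j$. Since $f(c_j,x,y)=0$ whenever $x\in L_j$ or $y\in Ew_j$, the set $\Sigma_j$ contains $\{c_j\}\times\{0,v_j\}\times Y$ and $\{c_j\}\times X\times\{0,w_j\}$. By Euler's formula for the different, the dual of $T$ under the trace form of $E^\Sigma$ is $\delta^{-1}T$, where
$$\delta=G(x)H(y)\frac{\partial f}{\partial t}=G(x)H(y)\big(P'(t)+\langle x,y\rangle\big).$$

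For $a\in\mathcal O[t,x,y]$ the polynomial $a_1(t,y)=\sum_{x\in X}a(t,x,y)/G(x)$ has coefficients in $\mathcal O$, again by Euler's formula. Define $\pi(a)\in M\otimes E$ by
$$\langle\pi(a),w_j\rangle=a_1(c_j,w_j)-a_1(c_j,0).$$
The right hand side depends only on the restriction of $a$ to $\Sigma_j$. Write the part of $a_1$ which is linear in $y$ as $\sum_it^i\langle m_i,y\rangle$ with $m_i\in M$. Then $\pi(a)-\sum_i\Theta^im_i$ pairs with every $w_j$ into $l^{2n}\mathcal O$, so it lies in $M$. Thus we have defined a map $\pi:T\rightarrow M$ which satisfies $(b)$.

By symmetry there is a map $\pi':T\rightarrow M^\vee$ such that
$$\langle v_j,\pi'(a)\rangle=\sum_{y\in Y}\frac{a(c_j,v_j,y)-a(c_j,0,y)}{H(y)}.$$
Let $\iota:M\rightarrow T$ be its transpose $M\rightarrow\delta^{-1}T$ multiplied by $\delta$. The function $a=\iota(v_j)$ is supported on $\{c_j\}\times\{0,v_j\}\times Y$, where its values are
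$$a(c_j,v_j,y)=G(v_j)\big(P'(c_j)+\langle v_j,y\rangle\big),\qquad a(c_j,0,y)=-G(0)P'(c_j).$$
So $\iota$ satisfies $(b)$, and $a_1(c_j,y)=\langle v_j,y\rangle$ for every $y\in Y$. Therefore $\pi(\iota(v_j))=v_j$.
\end{proof}

The next lemma is a variant of the numerical criterion of \cite{Wi}.

\begin{lemma}\label{criterion} Let $T$ be a coefficient ring. Then $\mathfrak d_T$ is generated by a non-zero-divisor. If $R\rightarrow T$ is a surjection from a complete noetherian local $\Lambda$-algebra and $\Fitt(\Omega_R\otimes_RT)=\mathfrak d_T$, then $R=T$.
\end{lemma}
\begin{proof} Write $R=\Lambda[[x_1,\ldots,x_n]]/I'$ and $T=\Lambda[[x_1,\ldots,x_n]]/I$ with $I'\subseteq I$. The ideal $I$ is generated by an $n$-tuple $f$. Its Jacobian determinant generates $\mathfrak d_T$, and it is a non-zero-divisor because $T\otimes\mathbb Q_l$ is \'etale over $\mathbb Q_l$. The ideal $\Fitt(\Omega_R\otimes_RT)$ is generated by the Jacobian determinants of the $n$-tuples $f'$ of elements of $I'$. If $f'=af$ for a matrix $a$, then in $T$ the Jacobian determinant of $f'$ is $\det(a)$ times that of $f$. So one of the matrices $a$ is invertible, and $I'=I$.
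\end{proof}

\section{Drinfeld modular curves}

We call a finite subfield of $k$ {\it admissible} if its cardinality is not congruent to $1$ modulo $l$. For example $\mathbb F_{p^n}$ is admissible whenever $n$ is prime to $l-1$. A bar denotes base change to $k$, and $\epsilon$ is the $l$-adic cyclotomic character. Let $T$ be a coefficient ring. Reduction modulo $\mathfrak m$ is indicated by the subscript $\mathbb F$, and $N$ always denotes a $T$-module of finite cardinality.

For a rank two local system $\rho$ over $T$, let $\mathcal M$ be the local system of its endomorphisms of trace zero. We say that $\rho$ is {\it minimally ramified} along a divisor if the inertia group acts through its quotient $\mathbb Z_l(1)$, and a generator acts in some basis by
$$u=\begin{pmatrix}1&1\\0&1\end{pmatrix}.$$
Over any local $\mathbb Z_l$-algebra, a matrix with trace $2$ and determinant $1$ which is non-trivial modulo the maximal ideal has a cyclic vector, and so it is conjugate to $u$. Since $l$ is odd, $u$ acts on $\mathfrak{sl}_2(T)$ as a single Jordan block of size three. Also recall that $\mathfrak{sl}_2(\mathbb F)$ is a simple $\mathbb F_l[SL_2(\mathbb F)]$-module.

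\begin{defn}\label{minimal} Let $B$ be a smooth, projective, geometrically connected curve over an admissible field $\kappa$, and let $j:B^\circ\rightarrow B$ be the complement of a non-empty finite set $\Delta$ of closed points. We say that $\rho:\pi_1(B^\circ)\rightarrow GL_2(T)$ is {\it minimal} if $\det\rho=\epsilon$, the image of $\pi_1(\overline B^\circ)$ is $SL_2(T)$, and $\rho$ is minimally ramified at every point of $\Delta$. In this case we put
$$V=H^1(\overline B,j_*\mathcal M),\qquad L(B,\rho)=\det(1-\Frob\mid V)\in T.$$
\end{defn}

This makes sense for the following reason. The sheaf $j_*\mathcal M$ is flat over $T$, its formation commutes with tensoring by $N$, and $j_*\mathcal M_{\mathbb F}$ has cohomology only in degree one. So $V$ is free over $T$, and $V\otimes N=H^1(\overline B,j_*(\mathcal M\otimes N))$. The trace form and Poincar\'e duality give a perfect alternating pairing $V\times V\rightarrow T(-1)$.

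\begin{lemma}\label{RT} Let $\rho$ be minimal, and let $R$ be the universal ring for those deformations of $\rho_{\mathbb F}$ which have determinant $\epsilon$ and are minimally ramified at the points of $\Delta$. If $L(B,\rho)$ generates $\mathfrak d_T$, then $R=T$.
\end{lemma}
\begin{proof} In every deformation the inertia groups act through pro-$l$ groups. So minimal ramification is the closed condition that a generator has trace $2$, and $R$ exists. The map $R\rightarrow T$ is surjective because every element of $T$ is a trace. The module $\Hom_T(\Omega_R\otimes T,N)$ classifies the lifts of $\rho$ to $T\oplus N$ of the given type. These correspond to the classes in $H^1(B^\circ,\mathcal M\otimes N)$ which vanish on the inertia groups, so this module is
$$H^1(B,j_*(\mathcal M\otimes N))=(V\otimes N)^{\Frob=1}.$$
Hence $\Omega_R\otimes T$ is the cokernel of $1-\Frob$ on $V^\vee$. Its Fitting ideal is generated by $L(B,\rho)$, and we conclude by Lemma \ref{criterion}.
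\end{proof}

Next we recall what we need about modular curves. Let $K$ be the function field of $B$, let $\infty$ be a place of $K$, and let $\mathfrak n$ be a reduced effective divisor prime to $\infty$. Let $X$ be the smooth compactification over $K$ of the coarse moduli scheme of rank two Drinfeld modules for $(K,\infty)$ with a $\Gamma_0(\mathfrak n)$-structure, and put $J(X)=\Pic^0(X)$. It is equipped with the Hecke operators $T_v,S_v$ for $v\nmid\mathfrak n\infty$ and $U_v$ for $v\mid\mathfrak n$. We write $G_v$ for a decomposition group at $v$, and $q_v$ for the cardinality of the residue field.
\begin{enumerate}
\item[(D1)] We have $T_lJ(X)\otimes\overline{\mathbb Q}_l=\bigoplus_\sigma\mathcal A_\sigma\otimes\sigma$. Here $\sigma$ runs through the irreducible two-dimensional Galois representations of $K$ which have unramified determinant and conductor at most $\mathfrak n+\infty$, and whose restriction to $G_\infty$ is a non-split extension of the trivial character by $\epsilon$. The space $\mathcal A_\sigma\neq0$ consists of the $\Gamma_0(\mathfrak n)$-invariant vectors in the finite part of the corresponding cuspidal representation. With a suitable normalisation, $T_v$ and $q_vS_v$ act on it by the trace and the determinant of $\sigma(\Frob_v)$. On the local factor of $\mathcal A_\sigma$ at $v\mid\mathfrak n$, the operator $U_v$ has the same characteristic polynomial as $\Frob_v$ on the inertia coinvariants of $\sigma$. (This is Theorem 2 of \cite{Dr} together with the Langlands correspondence for $GL_2$, for which see \cite{La}.)
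\item[(D2)] The variety $J(X)$ has split toric reduction at $\infty$. Its period lattice is $H_1(\mathcal G,\mathbb Z)$, where $\mathcal G$ is the disjoint union of the quotients of the Bruhat--Tits tree by the arithmetic groups which uniformise the components of $X$. In particular $H_1(\mathcal G,\mathbb Z_l)$ is the largest torsion-free quotient of $T_lJ(X)$ on which the inertia group at $\infty$ acts trivially. If we multiply the coefficient of each edge in a cycle by the order of its stabiliser, we get a Hecke-equivariant map from $H_1(\mathcal G,\mathbb Z)$ to the group of $\mathbb Z$-valued cuspidal harmonic cochains. (See \cite{Dr} and sections 3, 4, 7 and 9 of \cite{GR}.)
\end{enumerate}

\begin{thm}\label{modular} Assume that $\rho$ is minimal and that $L(B,\rho)$ generates $\mathfrak d_T$. Then there are a smooth projective curve $X$ over $K$ and an integer $n$ such that $\rho$ is a direct summand of $(T_lJ(X))^n$, as a $\mathbb Z_l$-linear representation of an open subgroup of the absolute Galois group of $K$.
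\end{thm}
\begin{proof} Fix $\infty\in\Delta$. By minimal ramification and the relation between Frobenius and tame inertia, $\rho|_{G_\infty}$ is an extension of $\chi$ by $\epsilon\chi$, where $\chi$ is unramified and $\chi^2=1$. Choose a character $\eta$ of $\Gal(k/\kappa)$, of $2$-power order, whose restriction to $G_\infty$ is $\chi$. We have $R=T$ by Lemma \ref{RT}. This equality is preserved by unramified extensions of $\Lambda$, and it is enough to prove the theorem after such an extension. So we may assume that $\eta$ takes values in $\Lambda$.

The geometric monodromy group of $\rho_{\mathbb F}$ is $SL_2$ of a field with more than nine elements. Hence by the Chebotarev theorem there is a place $w\notin\Delta$ of odd degree such that the eigenvalues of $\rho_{\mathbb F}(\Frob_w)$ lie in $\mathbb F$, and their ratio is different from $1$ and $q_w^{\pm1}$. Let $\mathfrak n$ be the sum of $w$ and the points of $\Delta-\{\infty\}$, and let $X$ be the modular curve above. Consider the $\Lambda$-algebra generated by the Hecke operators acting on $T_lJ(X)\otimes\Lambda$. By (D1), the representation $(\rho\otimes\eta)_{\mathbb F}$ and a choice of one of its eigenvalues at $w$ define a maximal ideal of this algebra. Let $\mathbb T$ and $H$ be the localisations of the algebra and of $T_lJ(X)\otimes\Lambda$ at this ideal.

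First we determine $\mathbb T$. Every $\sigma$ which contributes to $H$ is a lift of $(\rho\otimes\eta)_{\mathbb F}$. So it is unramified at $w$, by the choice of $w$. At the points of $\Delta$ it has non-trivial unipotent monodromy, since it is ramified with conductor one and unramified determinant. Therefore $\sigma$ contributes exactly once, and $\mathbb T$ is reduced. By \cite{Ca} there are a representation $\rho_{\mathbb T}$ over $\mathbb T$ interpolating these $\sigma$, and a faithful $\mathbb T$-module $Q$, such that $H=Q\otimes_{\mathbb T}\rho_{\mathbb T}$.

Let $G$ be the largest $l$-group quotient of the finite group $\Pic(B)/\langle\infty\rangle$. Then $\det\rho_{\mathbb T}=\epsilon\eta^2\psi^2$ for a character $\psi:G\rightarrow\mathbb T^*$. The deformation $\rho_{\mathbb T}\otimes(\eta\psi)^{-1}$ and the character $\psi$ define a homomorphism
$$T[G]=R[G]\longrightarrow\mathbb T.$$
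Its image contains the $T_v$ and the $S_v$. It also contains the $U_v$, by Hensel's lemma. Indeed for $v\in\Delta-\{\infty\}$ the operator $U_v$ is a square root of $(\eta\psi)^2(\Frob_v)$, and $U_w$ is a root of a polynomial over the image whose reduction is separable. The homomorphism is injective, too. For $T[G]$ is reduced and flat, and each of its $\overline{\mathbb Q}_l$-valued points over $\Lambda$ gives one of the representations in (D1), so it factors through $\mathbb T$. Thus $\mathbb T=T[G]$, and this ring is Gorenstein.

Next we show that $Q$ is free of rank one. The inertia coinvariants of $H$ at $\infty$ are isomorphic to $Q$, which is torsion-free. So by (D2) the module $Q$ is the localisation of $H_1(\mathcal G,\Lambda)$. We claim that the stabilisers of the edges have order prime to $l$. Let $\gamma\in GL_2(K)$ lie in such a stabiliser and satisfy $\gamma^l=1$. Its eigenvalues lie in the quadratic extension of $\kappa$. They also lie in the residue field of $w$, since $\gamma$ belongs to an Iwahori subgroup at $w$. As $w$ has odd degree they lie in $\kappa$, and as $\kappa$ is admissible we get $\gamma=1$. Therefore $Q/lQ$ embeds in the space of $\mathbb F$-valued cuspidal harmonic cochains.

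Let $f$ be such a cochain, regarded as a function on $GL_2(K)\backslash GL_2(\mathbb A_K)$, and assume that it is killed by the maximal ideal of $\mathbb T$. Since $K\backslash\mathbb A_K$ is a pro-$p$ group, $f$ has a Whittaker expansion with coefficients in $\overline{\mathbb F}$. The Hecke relations, and harmonicity at $\infty$, determine all the coefficients from the first one. If they all vanish, then $f$ vanishes on the adelic points of the Borel subgroup, and so $f=0$ by weak approximation for $\mathbb P^1$. Hence the socle of $Q/lQ$ is one-dimensional. By Nakayama's lemma the faithful module $\Hom_\Lambda(Q,\Lambda)$ is cyclic, so it is isomorphic to $\mathbb T$. As $\mathbb T$ is Gorenstein, we get $Q\cong\mathbb T$.

We have shown that $H\cong\rho\otimes\eta\psi$ over $T[G]$. On the kernel of $\eta\psi$ this is a sum of copies of $\rho$, and $H$ is a direct summand of $T_lJ(X)\otimes\Lambda$.
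\end{proof}

\section{Symplectic transvections}

Let $W$ be a free module of finite rank over a coefficient ring $T$, equipped with a perfect alternating form. We regard a subset $X\subset W$ as a graph, by joining $x$ and $y$ when $\langle x,y\rangle$ is a unit.

\begin{prop}\label{span} Let $\Gamma$ be a subgroup of $Sp(W)$, and let $\phi$ be a similitude of $W$ whose multiplier $\mu$ is not congruent to $1$ modulo $\mathfrak m$. Let $X\subset W$ be a subset and let $W_0$ be its span. Assume the following:
\begin{enumerate}
\item[$(a)$] for every $x\in X$ there is a unit $t$ such that $w\mapsto w+t\langle w,x\rangle x$ lies in $\Gamma$,
\item[$(b)$] the graph $X$ is connected,
\item[$(c)$] we have $(\phi-1)W\subseteq W_0$.
\end{enumerate}
Then the ideal $\mathfrak a$ generated by the elements $\det(1-\phi\gamma)$, for $\gamma\in\Gamma$, contains $\Fitt(W/W_0)$.
\end{prop}
\begin{proof} Let $\mathcal E$ be the $T$-span of the operators $\wedge\gamma$, for $\gamma\in\Gamma$, on the exterior algebra $\bigwedge W$. It is an algebra. Let $\str$ denote the alternating sum of the traces on the graded pieces. Then $\str(\wedge\phi\circ e)\in\mathfrak a$ for every $e\in\mathcal E$. For $\beta\in\mathfrak{sp}(W)$ let $D(\beta)$ be its extension to a derivation of $\bigwedge W$. The elements $\beta$ with $D(\beta)\in\mathcal E$ form a Lie algebra $\mathfrak g$ over $T$.

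For $x,y\in W$ define $x\cdot y\in\mathfrak{sp}(W)$ by $w\mapsto\langle w,x\rangle y+\langle w,y\rangle x$. Since $x\cdot x$ has image in $Tx$, we have $\wedge(1+t\,x\cdot x)=1+tD(x\cdot x)$. So $x\cdot x\in\mathfrak g$ for every $x\in X$, by $(a)$. We also have
$$[y\cdot y,x\cdot z]=2\langle x,y\rangle\,y\cdot z+2\langle z,y\rangle\,y\cdot x.$$
Let $x,y\in X$ be adjacent. Taking $z=x$ we get $y\cdot x\in\mathfrak g$. The same formula then shows that $x\cdot z\in\mathfrak g$ implies $y\cdot z\in\mathfrak g$. By $(b)$ we conclude that $x\cdot y\in\mathfrak g$ for all $x,y\in W_0$.

Write $W=W_1\oplus W_2$, where both summands are stable under $\phi$, and $\phi-1$ is topologically nilpotent on $W_1$ and invertible on $W_2$. By $(c)$ we have $W_2\subseteq W_0$. So $W/W_0=W_1/P$, where $P=W_0\cap W_1$. Let $W_\mu$ be the summand of $W$ on which $\phi-\mu$ is topologically nilpotent. Since $\mu\not\equiv1$, the module $W_1$ is isotropic, while $W_\mu$ is contained in $W_2$, is orthogonal to $W_2$, and is in perfect duality with $W_1$. Therefore for $x\in P$ and $y\in W_\mu$ the endomorphism $x\cdot y$ preserves $W_1$ and $W_2$. On $\bigwedge W=\bigwedge W_1\otimes\bigwedge W_2$ we have
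$$D(x\cdot y)=e_xi_y\otimes1+1\otimes D(x\cdot y|_{W_2}),$$
where $e_x$ is the exterior product with $x$, and $i_y$ is the contraction with $\langle\cdot,y\rangle$.

Let $x_1,\ldots,x_n\in P$ and $y_1,\ldots,y_n\in W_\mu$. We claim that
$$\str\big(\wedge(\phi|_{W_1})\circ e_{x_1}i_{y_1}\cdots e_{x_n}i_{y_n}\big)\in\mathfrak a.$$
Indeed, expand the element $\str(\wedge\phi\circ D(x_1\cdot y_1)\cdots D(x_n\cdot y_n))$ of $\mathfrak a$. We get the expression above multiplied by the unit $\det(1-\phi|_{W_2})$, plus a linear combination of similar expressions with fewer factors. So the claim follows by induction on $n$.

Using the relation $i_ye_x+e_xi_y=\langle x,y\rangle$ and another induction, we see that the claim also holds for the operator $e_{x_1}\cdots e_{x_n}i_{y_n}\cdots i_{y_1}$. Now let $n$ be the rank of $W_1$ and let $y_1,\ldots,y_n$ be a basis of $W_\mu$. Then this operator vanishes in degrees less than $n$, and in degree $n$ it is multiplication by $\det(\langle x_a,y_b\rangle)$. As $\det(\phi|_{W_1})$ is a unit, all these determinants lie in $\mathfrak a$. They generate $\Fitt(W_1/P)$.
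\end{proof}

\section{Monodromy of hyperplane sections}

Let $\rho$ be a representation with values in $GL_2(T)$ and determinant $\epsilon$. Every $\mathbb Z_l$-linear derivation $\partial:T\rightarrow N$ defines a cocycle $(\partial\rho)\rho^{-1}$ with values in $\mathcal M\otimes N$. Its class does not depend on the choice of basis, so it vanishes on the inertia group wherever $\rho$ is minimally ramified. If the class vanishes on a subgroup with image $SL_2(T)$, then $\partial$ kills all traces, so $\partial=0$.

\begin{defn}\label{rigid} Let $S$ be a smooth, projective, geometrically connected surface over an admissible field $\kappa$. Let $D\subset S$ be a divisor such that $\overline D$ has simple normal crossings and a negative definite intersection matrix, and put $S^\circ=S-D$. We say that $\rho:\pi_1(S^\circ)\rightarrow GL_2(T)$ is {\it rigid} if the following holds:
\begin{enumerate}
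\item[$(a)$] we have $\det\rho=\epsilon$, and the image of $\pi_1(\overline S^\circ)$ is $SL_2(T)$,
\item[$(b)$] the map $\Der(T,N)\rightarrow H^1(\overline S^\circ,\mathcal M\otimes N)$ is surjective for every $N$,
\item[$(c)$] the inertia group of every component of $\overline D$ acts through a pro-$l$ group, and $\rho$ is minimally ramified along at least one component.
\end{enumerate}
\end{defn}

\begin{thm}\label{curve} Let $\rho$ be rigid and let $C\subset S^\circ$ be a complete curve. Then there are an admissible extension $\kappa'$ of $\kappa$ and a smooth, projective, geometrically connected curve $B\subset S_{\kappa'}$ meeting $C$, such that the restriction of $\rho$ to $B\cap S^\circ$ is minimal and $L(B,\rho)$ generates $\mathfrak d_T$.
\end{thm}

The proof occupies the rest of this section. After blowing up some points of $D$, we may assume that $D=D'+D''$, where both parts are non-empty, $D'$ is smooth, and $\rho$ is minimally ramified along $D'$.

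\begin{lemma}\label{system} There are a line bundle $\mathcal L$ on $S$, a section $s_0$ of $\mathcal L$ with no zeros on $D''$, and an effective divisor $Z$ with support $D''$ and multiplicities prime to $p$, such that the sections of $\mathcal L(-Z)$ separate $3$-jets at any two points of $\overline S$.
\end{lemma}
\begin{proof} Over $k$ every negative definite curve on a smooth projective surface can be contracted to get a normal projective surface (Theorem 2.9 of \cite{Ar}). So there is an effective divisor $H$ on $S$, disjoint from $D''$, which is the pull-back of an ample divisor under the contraction of $\overline D''$. By negative definiteness there is an effective divisor $Z_0$ on $S$, supported on $D''$, which has negative degree on every component of $\overline D''$. Then $mH-Z_0$ is ample for some $m$. Take $\mathcal L=\mathcal O(pamH)$ and $Z=paZ_0+D''$, where $a$ is large.
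\end{proof}

The space $\kappa s_0\oplus H^0(S,\mathcal L(-Z))$ defines a morphism from $S$ to a projective space $\mathbb P$. It maps $D''$ to one point, and it embeds $S-D''$ in the complement of this point. Let $\mathbb P^\vee$ be the dual projective space, let $n$ be its dimension, and let $\mathbb A\subset\mathbb P^\vee$ be the affine space $s_0+H^0(S,\mathcal L(-Z))$. The curves parametrised by $\mathbb A$ avoid $D''$, and they meet both $D'$ and $C$. Let $U\subset\mathbb A$ be the open set of those curves which are smooth and transversal to $D'$.

Since $\rho$ is tame along $D'$, the cohomology of the curves in $U$, with coefficients in any local system derived from $\rho$, is locally constant on $U$ (see XIII.2.9 of \cite{SGA1}). The Frattini subgroup of $SL_2(T)$ is open, so Bertini's theorem shows that a general curve in $U$ is geometrically connected and has geometric monodromy group $SL_2(T)$. Hence this holds for every curve in $U$. So the restriction of $\rho$ to any curve in $U$ defined over an admissible field is minimal.

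The modules $V$ of Definition \ref{minimal} form a local system on $U$. We use the same letter for its fibre at a geometric point, and we put $W=V^\vee$. Let $\Gamma\subseteq Sp(W)$ be the image of $\pi_1(\overline U)$. The cocycles above give injections $\Der(T,N)\rightarrow V\otimes N$, and hence a surjection
$$W\longrightarrow\Omega_T.$$
This map is invariant under the whole of $\pi_1(U)$, because the cocycles are defined on $\pi_1(S^\circ)$.

Let $\ell\subset\overline{\mathbb P}^\vee$ be a general line. By Bertini's theorem $\pi_1(\ell\cap\overline U)$ has the same image in $GL(W_{\mathbb F})$ as $\Gamma$. By Lemma \ref{system} and the usual dimension count, the base locus of $\ell$ is finite, reduced and contained in $\overline S^\circ$, and the members of $\ell$ outside $\overline U$ are of the following three types.
\begin{enumerate}
\item[(I)] Curves in $\overline{\mathbb A}$ which are transversal to $D'$, and whose only singularity is one ordinary node in $\overline S^\circ$.
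\item[(II)] Smooth curves in $\overline{\mathbb A}$ which are transversal to $D'$ except at one point. At this point the map $\overline D'\rightarrow\ell$ has ramification index $2$, and its different has valuation $1$ if $p\neq2$, and $2$ if $p=2$. There is at least one member of this type.
\item[(III)] The member at infinity $Z+B_\infty$, where $B_\infty$ is smooth and $B_\infty+\overline D$ has simple normal crossings.
\end{enumerate}

\begin{lemma}\label{local} Let $I$ be the inertia group at a point of $\ell-\overline U$. Then the following holds:
\begin{enumerate}
\item[$(a)$] In case {\rm(I)} we have $(h-1)^2=0$ on $W$ for every $h\in I$.
\item[$(b)$] In case {\rm(II)} we have $W=\Pi\oplus\Pi^\perp$, where $I$ acts trivially on $\Pi^\perp$, and $\Pi$ has a basis $x,x'$ in which $I$ acts by matrices $\pm\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)$. The minus sign occurs, and the plus sign occurs together with a unit $a$.
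\item[$(c)$] In case {\rm(III)} the action of $I$ on $W_{\mathbb F}$ is tame.
\end{enumerate}
\end{lemma}
\begin{proof} It is enough to prove the corresponding claims for $V$. Let $\mathcal B$ be the pencil over the completed local ring $k[[t]]$ of $\ell$. In case (I) the group $I$ acts trivially on the cohomology of the special fibre, and also on the vanishing cycles at the node (expos\'e XV of \cite{SGA7}). This proves $(a)$.

In case (II) let $z$ be the point of tangency, and let $\mathcal F$ be the pull-back to $\mathcal B$ of the direct image of $\mathcal M$ on $S$. Its vanishing cycles are supported at $z$. In a relative local coordinate $b$ at $z$, the divisor $D'$ is defined by a quadratic Eisenstein polynomial $g(b)$ over $k[[t]]$, whose discriminant $\delta$ has valuation $1$ or $2$. Put $M=\mathfrak{sl}_2(T)$. Let $\mathcal F_0$ be the direct image on $\mathbb A^1$ of the local system on $\mathbb G_m$ with fibre $M$, on which a generator of $\mathbb Z_l(1)$ acts by $u$. By Abhyankar's lemma $\mathcal F$ is isomorphic to $g^*\mathcal F_0$ on the strict henselisation at $z$. So we may compute the vanishing cycles using the sheaf $g^*\mathcal F_0$ on $\mathbb A^1_{k[[t]]}$. This sheaf is tame along infinity, and it has no other vanishing cycles.

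The local systems involved are unipotent, so their cohomology is that of the pro-$l$ fundamental groups. On both geometric fibres $H^0$ is $M^u$. On the special fibre $H^1$ vanishes, and so does $H^1(\mathbb A^1,\mathcal F_0)$. On the geometric generic fibre write $b=b_1+(b_2-b_1)\tau$, where $b_1,b_2$ are the roots of $g$. Then
$$g=\delta\cdot\tau(\tau-1).$$
The pro-$l$ fundamental group of $\mathbb A^1-\{0,1\}$ is free on two inertia generators, and both act by $u$. So the module $\Phi$ of vanishing cycles, which is $H^1$ of this fibre, is the quotient of $(u-1)M\oplus(u-1)M$ by the diagonal. Thus $\Phi\cong(u-1)M$ is free of rank two, and $u$ acts on it as a single Jordan block.

By the formula for $g$, an element $h\in I$ acts on $\Phi$ as $u^{c(h)}$, composed with the involution $\tau\mapsto1-\tau$ if $h$ exchanges $b_1$ and $b_2$. Here $c:I\rightarrow\mathbb Z_l$ is the Kummer character of $\delta$, which is surjective because $l$ is odd. The invariants of the involution are $H^1(\mathbb A^1,\mathcal F_0)=0$, so it acts as $-1$. In particular the kernel $I'$ of $I\rightarrow\mathbb Z_l(1)$, whose order is prime to $l$, acts on $\Phi$ by a non-trivial quadratic character. In the exact sequence
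$$0\longrightarrow H^1(\mathcal B_k,\mathcal F)\longrightarrow V\longrightarrow\Phi\longrightarrow H^2(\mathcal B_k,\mathcal F)$$
the group $I$ acts trivially on the outer terms. Therefore $V$ is the orthogonal direct sum of $V^{I'}=V^I$ and a copy of $\Phi$, which proves $(b)$.

In case (III) the scheme $\mathcal B$ is regular. The union of its special fibre and $D'$ has simple normal crossings, and the multiplicities of the special fibre are prime to $p$. Let $j$ be the inclusion of the complement of $D'$ in the generic fibre. Then $V_{\mathbb F}$ is a quotient of $H^1$ of the geometric generic fibre with coefficients in $j_!\mathcal M_{\mathbb F}$. At each point of the special fibre the local fundamental group acts on $\mathcal M_{\mathbb F}$ through an $l$-group, by Abhyankar's lemma. So locally $j_!\mathcal M_{\mathbb F}$ is an iterated extension of copies of $j_!\mathbb F_l$. The wild inertia group acts trivially on the nearby cycles of the constant sheaves on $\mathcal B$ and on $D'$ (see I.3.3 of \cite{SGA7} and section 2 of \cite{RZ}). Since it is a pro-$p$ group, claim $(c)$ follows.
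\end{proof}

We call a finite $\mathbb Z_l[\Gamma]$-module {\it unipotent} if all of its Jordan--H\"older factors are trivial.

\begin{lemma}\label{radon} The following holds:
\begin{enumerate}
\item[$(a)$] the module $V_{\mathbb F}$ has exactly one non-trivial Jordan--H\"older factor, counted with multiplicity,
\item[$(b)$] every unipotent submodule of $V\otimes N$ lies in the image of $\Der(T,N)$.
\end{enumerate}
\end{lemma}
\begin{proof} We work over $k$, with sheaves of $\mathbb Z/l^a\mathbb Z$-modules for a large $a$. Let $\mathcal R$ be the Radon transform, that is, the pull-back from $\mathbb P$ to the incidence variety, followed by the push-forward to $\mathbb P^\vee$ and the shift $[n-1]$. For a perverse sheaf $K$, the perverse cohomology sheaves of $\mathcal RK$ in non-zero degrees are constant. Moreover $\mathcal R$ induces an equivalence between the categories of perverse sheaves on $\mathbb P$ and on $\mathbb P^\vee$, both taken modulo constant sheaves (see \cite{Br}, and 1.6.1 of \cite{Be} for these coefficients).

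Let $K_N$ be the intermediate extension of $\mathcal M\otimes N[2]$ under the immersion $\overline S^\circ\rightarrow\mathbb P$. Along $D'-D''$ it is the shifted ordinary direct image. So the restriction of $\mathcal RK_N$ to $\overline U$ is $V\otimes N[n]$, and in particular $\mathcal RK_N$ is perverse. The perverse sheaf $K_{\mathbb F}$ is simple, so $\mathcal RK_{\mathbb F}$ has a single non-constant Jordan--H\"older factor $\mathcal P$. The restriction of $\mathcal P$ to $\overline U$ is simple or zero. By part $(b)$ of Lemma \ref{local} the module $V_{\mathbb F}$ is not unipotent. So this restriction is simple and non-trivial, and we get $(a)$.

Let $V'\subseteq V\otimes N$ be unipotent, and extend $V'[n]$ to a perverse subsheaf $\mathcal Q$ of $\mathcal RK_N$. Every simple subobject of $K_N$ is isomorphic to $K_{\mathbb F}$. So if $\mathcal Q$ were not constant, it would have $\mathcal P$ as a factor, by the equivalence above. This is impossible because $V'$ is unipotent. Hence $\mathcal Q$ is constant, and the elements of $V'$ are restrictions of classes in
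$$H^{-n}(\mathbb P^\vee,\mathcal RK_N)=\bigoplus_{i=0}^{n-1}H^{-1-2i}(\mathbb P,K_N)(-i)=H^{-1}(\mathbb P,K_N).$$
Therefore they are restrictions of classes in $H^1(\overline S^\circ,\mathcal M\otimes N)$, and we conclude by condition $(b)$ of Definition \ref{rigid}.
\end{proof}

Let $X\subset W$ be the union of the $\Gamma$-orbits of the vectors $x$ in part $(b)$ of Lemma \ref{local}, taken over all members of type (II). Let $W_0$ be the span of $X$.

\begin{lemma}\label{connected} The module $W_0$ is the kernel of $W\rightarrow\Omega_T$, and the graph $X$ is connected.
\end{lemma}
\begin{proof} Every $x\in X$ is non-zero in $W_{\mathbb F}$, and some element of $\Gamma$ sends $x$ to $-x$. So $x$ maps to zero in $\Omega_T$, and the image $W'$ of $W_0$ in $W_{\mathbb F}$ is not unipotent. By part $(a)$ of Lemma \ref{radon} the quotient $W_{\mathbb F}/W'$ is unipotent. Hence so is the submodule $\Hom_T(W/W_0,N)$ of $V\otimes N$, for every $N$. By part $(b)$ of the same lemma every homomorphism $W\rightarrow N$ which kills $W_0$ factors through $\Omega_T$. This proves the first claim.

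Let $P$ be the quotient of $W'$ by the radical of the form. The orthogonal complement of $W'$ is dual to $W_{\mathbb F}/W'$, so it is unipotent. Therefore the elements of $X$ have non-zero images in $P$. Let $W''$ be a submodule of $W'$. Then either $W''$ or $W'/W''$ is unipotent. In the first case every $x\in X$ is orthogonal to $W''$, and in the second case every $x\in X$ lies in $W''$, because $x$ is an eigenvector with eigenvalue $-1$. Hence $P$ is irreducible.

Let $P_1,\ldots,P_m\subseteq P$ be the spans of the connected components of $X$. They are non-zero and pairwise orthogonal, and they span the non-degenerate space $P$. So $P$ is their direct sum, and $\Gamma$ permutes them transitively. This action defines a connected \'etale cover of $\ell\cap\overline U$ of degree $m$. We examine its ramification using Lemma \ref{local}.

Let $h$ be an inertia element of type (I). Then $v+h^2v=2hv$ for every $v\in P_i$. This forces $hP_i=P_i$, since otherwise neither $v$ nor $h^2v$ would have a component in $hP_i$.

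Let $h$ be an inertia element of type (II), and suppose that the corresponding vector $x$ lies in $P_1$. Then $hP_1=P_1$. If $i\neq1$ and $v\in P_i$, then $\langle v,x\rangle=0$, and so $hv-v$ is a multiple of $x$. Hence $hP_i\subseteq P_i\oplus P_1$, and therefore $hP_i=P_i$.

So the cover is \'etale over the affine line $\ell\cap\overline{\mathbb A}$, and it is tame at infinity. It must be trivial, that is, $m=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{curve}] Let $\phi\in\pi_1(U)$ be a lift of the Frobenius of $\kappa$. It acts on $W$ as a similitude with multiplier $|\kappa|^{\pm1}$, and it acts trivially on $W/W_0=\Omega_T$. By Lemmas \ref{local} and \ref{connected} we may apply Proposition \ref{span}. So the elements $\det(1-\phi\gamma)$, for $\gamma\in\Gamma$, generate an ideal containing $\mathfrak d_T$. Each of them lies in $\mathfrak d_T$, because the cokernel of $1-\phi\gamma$ surjects onto $\Omega_T$. Since $T$ is local and $\mathfrak d_T$ is principal, there is a $\gamma$ such that $\det(1-\phi\gamma)$ generates $\mathfrak d_T$.

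This property depends only on the image of $\phi\gamma$ in the finite group $G$ through which $\pi_1(U)$ acts on $W/\mathfrak m\mathfrak d_TW$. Let $\kappa'/\kappa$ be an extension whose degree is large and congruent to $1$ modulo $(l-1)|G|$. Then $\kappa'$ is admissible. By the Chebotarev theorem there is a point of $U(\kappa')$ whose Frobenius is conjugate to $\phi\gamma$ in $G$. The corresponding curve $B$ has the required properties.
\end{proof}

\section{Construction of the surface}

Let $F$ be a totally real field of degree $d\geq3$, let $\lambda$ be a prime of $F$ above $l$, and let $\mathcal O$ be the completion of $\mathcal O_F$ at $\lambda$. Fix an integer $n\geq4$ prime to $pl$. For a fractional ideal $\mathfrak c$ prime to $p$, let $\mathcal H$ be the moduli scheme over $\mathbb Z_p$ of $\mathfrak c$-polarised abelian schemes of dimension $d$, with an action of $\mathcal O_F$ and a $\mu_n$-level structure, as defined by Deligne and Pappas. The $\lambda$-adic Tate module of the universal abelian scheme is a rank two local system over $\mathcal O$ with determinant $\epsilon$. We will use the following facts, which hold even if $p$ ramifies in $F$.
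\begin{enumerate}
\item[(H1)] The special fibre $H$ of $\mathcal H$ is geometrically normal and geometrically irreducible of dimension $d$, and its singular locus is complete. It is the complement of a finite set in a normal projective variety $H^*$. (See \cite{DP}, \cite{Ch} and \cite{Di}.)
\item[(H2)] Over a finite extension of $\mathbb Z_p$ there is a proper morphism $\widetilde{\mathcal H}\rightarrow\mathcal H$, the splitting model, which is an isomorphism over the smooth locus. The scheme $\widetilde{\mathcal H}$ is the complement of a relative normal crossings divisor in a smooth proper scheme, its toroidal compactification. The universal abelian scheme extends to a semi-abelian scheme over the latter. (See \cite{PR}, \cite{Ra} and section 2 of \cite{RX}.)
\item[(H3)] The space $\mathcal H(\mathbb C)$ is connected, and its fundamental group is a congruence subgroup of $SL_2(F)$. By Serre's solution of the congruence subgroup problem \cite{Se}, the profinite completion of this group is a product $SL_2(\mathcal O)\times G'$, and it acts on the $\lambda$-adic Tate module through the first factor.
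\end{enumerate}
The local monodromies around the boundary components above a cusp generate the group of translations at that cusp. This group maps onto a Sylow $l$-subgroup of $SL_2(\mathcal O/\lambda)$. So the $\lambda$-adic Tate module is minimally ramified along some boundary component. By (H2) and Abhyankar's lemma this also holds on the special fibre.

\begin{prop}\label{surface} There are a coefficient ring $T$, a surface $S^\circ$ with a rigid representation $\rho$ as in Definition \ref{rigid}, and a complete curve $C\subset S^\circ$, with the following property. For every $b\in C(k)$ the module $T_lA$ is a direct summand of the stalk $\rho_b$, as a $\mathbb Z_l$-linear representation of an open subgroup of $\Gal(k/\mathbb F_p)$.
\end{prop}
\begin{proof} {\it The coefficient ring.} Choose a model of $A$ over a large finite field. Let $\pi_1,\ldots,\pi_{2g}\in\overline{\mathbb Q}_l$ be the eigenvalues of its Frobenius, which is semisimple. By the theorem of Honda and Tate (Th\'eor\`eme 2 of \cite{Ta2}) we may assume the following, for every $j$. There are a CM field $E_j\subset\overline{\mathbb Q}_l$ containing $\pi_j$, and an abelian variety $A_j$ over a number field with complex multiplication by $\mathcal O_{E_j}$, which has a good reduction over this finite field whose Frobenius is $\pi_j$.

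Let $E_0$ be the compositum of the $E_j$. By weak approximation and Krasner's lemma there is a totally real field $F\subset\overline{\mathbb Q}_l$ of degree $d\geq3$, containing the real subfield of $E_0$, whose closure $F_\lambda$ contains $E_0$ and has more than nine elements in its residue field. Put $E=E_0F$. The abelian variety $A_j\otimes_{\mathcal O_{E_j}}\mathcal O_E$ has dimension $d$ and an action of $\mathcal O_F$. After choosing a polarisation and a level structure, its reduction is a $k$-point $y_j$ of one of the schemes $\mathcal H$ above, which we call $\mathcal H_j$. Since $\lambda$ splits in $E$, the $\lambda$-adic Tate module at $y_j$ has a basis of eigenvectors for Frobenius, the first of which has eigenvalue $\pi_j$.

Put $M=T_lA\otimes\mathcal O$, and decompose $M\otimes F_\lambda$ into lines $L_j$ on which Frobenius acts by $\pi_j$. Let $T\subset\mathcal O^\Sigma$ be the ring given by Proposition \ref{lattice}. For $s\in\Sigma$ let $(\mathcal H_s,y_s)$ be a copy of $(\mathcal H_j,y_j)$ if $s\in\Sigma_j$, and a copy of $(\mathcal H_1,y_1)$ if $s$ lies in none of the $\Sigma_j$.

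{\it The local system.} Let $\rho_s$ be the $\lambda$-adic Tate module on $\mathcal H_s$. Let $D_s$ be a boundary component of the geometric special fibre of the toroidal compactification along which $\rho_s$ is minimally ramified. Fix a generator $\zeta$ of $\mathbb Z_l(1)$. Choose an isomorphism $\nu_s:\bigwedge^2\rho_s\rightarrow\mathcal O(1)$, and call a basis $e_s,e'_s$ of a stalk {\it normalised} if $\nu_s(e_s\wedge e'_s)=\zeta$. We scale $\nu_s$ so that the inertia element $\zeta$ at $D_s$ acts by $u$ in some normalised basis.

On $\prod_s\mathcal H_s$ we have the rank two local system $\prod_s\rho_s$ over $\mathcal O^\Sigma$. Let $\mathcal Y\rightarrow\prod_s\mathcal H_s$ be the finite \'etale cover which classifies its submodules $Te\oplus Te'$, where $e=(e_s)$, $e'=(e'_s)$, and every basis $e_s,e'_s$ is normalised. This notion does not depend on $\zeta$, so $\mathcal Y$ is defined over $\mathbb Z_p$. The fibres of the cover are copies of $SL_2(\mathcal O^\Sigma)/SL_2(T)$. On $\mathcal Y$ there is a tautological rank two local system $\rho$ over $T$, with determinant $\epsilon$. Let $Y$ be the special fibre of $\mathcal Y$.

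By (H3) the space $\mathcal Y(\mathbb C)$ is connected, and its profinite fundamental group is a product $SL_2(T)\times G''$, acting on $\rho$ through the first factor. As $SL_2(T)$ has no invariants in $\mathcal M\otimes N$, we get
$$H^1(\mathcal Y_{\mathbb C},\mathcal M\otimes N)=H^1(SL_2(T),\mathcal M\otimes N).$$
Because $\mathbb F$ has more than five elements, $T$ is the universal deformation ring of the standard representation of $SL_2(T)$ over $\mathbb F$, by the main theorem of \cite{Do} and \cite{EM}. So every lift to $T\oplus N$ of the standard representation over $T$ comes from a derivation. Hence the group above is $\Der(T,N)$.

Let $\widetilde Y$ be the geometric special fibre of the pull-back of $\mathcal Y$ to $\prod_s\widetilde{\mathcal H}_s$. By (H2) and XIII.2.9 of \cite{SGA1}, a locally constant sheaf of finite $l$-groups on $\prod_s\widetilde{\mathcal H}_s$ has the same $H^0$ and $H^1$ on the two geometric fibres. We apply this to direct images from $\mathcal Y$ and from its finite \'etale covers. We find that the smooth variety $\widetilde Y$ is connected, and that $\rho$ satisfies conditions $(a)$ and $(b)$ of Definition \ref{rigid} on it.

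{\it A point and a valuation.} Normalise the bases of eigenvectors at the points $y_s$ by scaling their second members. They define a point $y\in Y(k)$ with $\rho_y=Te\oplus Te'$. By part $(b)$ of Proposition \ref{lattice}, the maps
$$M\longrightarrow\rho_y,\quad m\mapsto\iota(m)e,\qquad\qquad\rho_y\longrightarrow M,\quad ae+a'e'\mapsto\pi(a)$$
commute with a power of Frobenius. So $M$, and hence $T_lA$, is a direct summand of $\rho_y$. The same is then true at the Galois conjugates of $y$.

Blow up $\prod_sD_s$ in the product of the toroidal compactifications over $k$. A generator of the inertia group of the exceptional divisor acts on each $\rho_s$ by $u$, in a normalised basis. So it preserves the corresponding $T$-submodule. Hence there is a divisorial valuation $v$ of the function field of $\overline Y$ at which $\rho$ is minimally ramified. The centre of $v$ on each $H_s^*$ is a cusp.

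{\it A projective model.} By Corollaire 5.7.12 of \cite{RG} there is a blow-up $H'_s\rightarrow H_s^*$, centred in the singular locus of $H_s$, whose part above $H_s$ dominates the special fibre of $\widetilde{\mathcal H}_s$ over $k$. Multiplying its ideal by the Galois conjugates, we may assume that it is defined over $\mathbb F_p$. Let $Y_1$ be the normalisation of $\prod_sH'_s$ in the function field of $Y$. The boundary of $Y_1$, that is, the complement of the pre-image of $\prod_sH_s$, has codimension $d\geq3$. The centre of $v$ on $Y_1$ is a closed point $c$ of the boundary.

Let $y'$ be a closed point of $Y_1$ above $y$. We can find a normalised blow-up $Y_2\rightarrow Y_1$, along an ideal supported at $y'$ and $c$, such that the fibre above $y'$ has codimension one and the centre of $v$ on $\overline Y_2$ is a divisor $D_v$. To achieve the latter, take functions vanishing at the centre of $v$ which have the same valuation, and whose ratios give a transcendence basis of the residue field of $v$. Add a high power of the maximal ideal, and multiply the resulting ideal by its conjugates.

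Let $Y_2^\circ\subset Y_2$ be the pre-image of $\prod_sH_s$, and let $Y_3$ be its smooth locus. There is a morphism $Y_2^\circ\rightarrow Y$, which lifts over $k$ to a proper birational morphism to $\widetilde Y$. So a dense open subset of $\overline Y_3$ is isomorphic to an open subset of $\widetilde Y$ whose complement has codimension at least two. By purity, conditions $(a)$ and $(b)$ hold on this open set. Therefore they hold on $Y_3$, too.

{\it The surface.} The union of the fields $\mathbb F_{p^a}$ with $a$ prime to $l-1$ is infinite. So over some admissible field $\kappa$ we can cut $Y_2$ by general hyperplanes until we get a surface $S'$. By Bertini's theorem $S'$ is geometrically integral, $S'\cap Y_3$ is smooth, and condition $(a)$ holds on $S'\cap Y_3$.

Condition $(b)$ holds there by Deligne's Lefschetz theorem for general hyperplanes (compare section 3.4 of \cite{Ka1}). We recall the argument. Let $j$ be the inclusion of a smooth variety of dimension $m$ in its projective closure. Then $Rj_*\mathcal M_{\mathbb F}$ commutes with restriction to a general hyperplane. By Artin's vanishing theorem, it has no compactly supported cohomology in degrees less than $m$ on the complement of the hyperplane. Both properties pass to $\mathcal M\otimes N$ by d\'evissage. So restriction to the hyperplane is an isomorphism on $H^1$ as long as $m\geq3$.

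Let $S\rightarrow S'$ be a resolution which is an isomorphism over $S'\cap Y_3$, and such that the complement $D$ of the pre-image $S^\circ$ of $Y_2^\circ$ is a divisor with simple normal crossings over $k$. Conditions $(a)$ and $(b)$ hold on $S^\circ$, because they hold on a dense open subset. The surface $S'$ avoids the proper transform of the boundary of $Y_1$, which has codimension at least three. So $D$ is contracted to $c$ by the generically finite map $S\rightarrow Y_1$. By the Hodge index theorem $\overline D$ is negative definite.

By (H2) the universal abelian schemes have semi-stable reduction along $D$, so the inertia groups act unipotently, and hence through pro-$l$ groups. The surface $S'$ meets $D_v$ transversally at general points, so $\rho$ is minimally ramified along some component of $\overline D$. Therefore $\rho$ is rigid. Finally $S'$ meets the fibre above $y'$ in a curve, and we let $C$ be a curve in $S$ lying over it.
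\end{proof}

\section{Algebraic cycles on abelian varieties}

\begin{proof}[Proof of Theorem \ref{summand}] The endomorphisms of $A$ which factor through a product of Jacobians form an ideal $I$ of $\End(A)$. It is enough to show that $I\otimes\mathbb Z_l$ contains the identity for every prime $l$ not dividing $p(p-1)$. For then the image of the identity in the finitely generated group $\End(A)/I$ has finite order, and this order is prime to all such $l$.

Fix $l$, and let $T$, $\rho$ and $C$ be as in Proposition \ref{surface}. Let $B$ be the curve given by Theorem \ref{curve}, let $K$ be its function field, and let $b$ be a point of $B\cap C$. By Theorem \ref{modular} there are a curve $X$ over $K$ and a finite separable extension $K'$ of $K$ over which $\rho$ is a direct summand of $(T_lJ(X))^n$. Choose a place of $K'$ above $b$. After enlarging $K'$ we may assume that $X$ has semi-stable reduction $X_0$ at this place. We may also assume that $T_lA$ is a direct summand of $\rho_b$ over its residue field.

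Then $T_lA$ is a direct summand of the inertia invariants of $(T_lJ(X))^n$, that is, of $(T_l\Pic^0(X_0))^n$ (expos\'e IX of \cite{SGA7}). The group $\Pic^0(X_0)$ is an extension of a product of Jacobians $J_0$ by a torus. For weight reasons every equivariant map from the Tate module of the torus to $T_lA$ is zero. So $T_lA$ is a direct summand of $T_l(J_0^n)$, equivariantly for a power of Frobenius. By Tate's theorem \cite{Ta1} the inclusion and the projection lie in $\Hom(A,J_0^n)\otimes\mathbb Z_l$ and $\Hom(J_0^n,A)\otimes\mathbb Z_l$. Hence the identity lies in $I\otimes\mathbb Z_l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tate}] Let $J=\Pic^0(C)$, $\alpha$ and $\beta$ be as in Theorem \ref{summand}. Choose a base point on each component of $C$, and let $f:C\rightarrow A$ be the composition of the Abel--Jacobi map and $\beta$. Poincar\'e duality and the Pontryagin product identify $H^{2g-2}(A,\mathbb Z_l(g-1))$ with $(\bigwedge^2T_lA)(-1)$. Consider the push-forward along the map $C\times C\rightarrow A$ given by $(x,y)\mapsto f(x)+f(y)$. On the middle K\"unneth component of $H^2(C\times C,\mathbb Z_l(1))$ it is the composition
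$$(T_lJ\otimes T_lJ)(-1)\xrightarrow{\ \beta\otimes\beta\ }(T_lA\otimes T_lA)(-1)\longrightarrow\big(\textstyle\bigwedge^2T_lA\big)(-1).$$
Both maps have sections which commute with a power of Frobenius, the first by Theorem \ref{summand} and the second because $l$ is odd. So every Tate class on the right is the image of a Tate class on the left. By Tate's theorem the Tate classes on the left form the module $\End(J)\otimes\mathbb Z_l$, which is spanned by the classes of divisorial correspondences on $C\times C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{divided}] On an abelian variety, consider the classes in $H^2(\cdot,\mathbb Z_l(1))$ all of whose divided powers are classes of cycles with coefficients in $\mathbb Z_l$. They form a $\mathbb Z_l$-module, and they are preserved by pull-backs. By Poincar\'e's formula the theta divisor of $J$ has this property. Hence so does the Poincar\'e bundle on $J\times J$, whose class is a linear combination of pull-backs of the theta divisor. Twice any divisor class on $J$ is a pull-back of this class, so every divisor class on $J$ has the property. Finally, if $\beta\circ\alpha$ is multiplication by $m$, then $m^2\theta=\alpha^*\beta^*\theta$, and $m$ is a unit in $\mathbb Z_l$.
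\end{proof}

\begin{rem}\label{excluded} The essential use of the condition $l\nmid p-1$ is in Proposition \ref{span}, which is false for similitudes with multiplier $1$. For example, suppose that $\phi=1$ and that $\Gamma$ is generated by the given transvections. Then every $\gamma-1$ comes from $W_0\otimes W_0$, so all the determinants lie in the square of the Fitting ideal. Schoen's theorem predicts that Theorem \ref{tate} also holds at the primes dividing $p-1$, but we do not know how to prove this.
\end{rem}

\end{document}
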